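# Stability thresholds of smooth and singular hypersurfaces of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbf P^{n+1}$ be a complex hypersurface of degree $d\ge3$, with $n\ge10d^4$. If $X$ is smooth, we prove that its stability threshold is at least $\frac{n(n+1)}{(n+d-1)(n+2-d)}$, with equality if and only if $X$ has a generalized Eckardt point. If $d\ge4$ and $X$ has any number of ordinary multiple points, of any multiplicities, we prove that $X$ is K-stable unless it is a cone. The proofs extend an optimal degeneration of $X$ to a degeneration of the ambient space, on which translations act.

---

This article is about the *stability threshold* $\delta(X)$ of a Fano hypersurface $X\subset\mathbf P^{n+1}$ of degree $d$. How small can it be when $X$ is smooth, and which singularities may $X$ acquire before it drops to $1$? Both questions concern K-stability, because of the following result.

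**(0.1) Theorem** (Liu–Xu–Zhuang [LXZ]). *Let $X$ be a klt Fano variety of dimension $n$. Then $X$ is K-stable if and only if $\delta(X)>1$. If $\delta(X)<\frac{n+1}n$, then $\delta(X)$ is computed by a prime divisor over $X$, and every such divisor degenerates $X$ to a klt Fano variety.*

All smooth Fano hypersurfaces of degree $d\ge3$ are expected to be K-stable, see [XZ, Problem 6]. Let $r=n+2-d$ be the index. Fujita [Fu] settled the case $r=1$, and Abban and Zhuang [AZ1, AZ2] the cases $r=2$ and $n\ge r^3$. Liu and Xu [LX] recently treated quartics and the range $n\le 2d$. For cubics, Kong–Shen–Zhao–Zhao and Pan–Wu have identified K-stability with GIT stability, see [LX, §1.3]. For a fixed $d\ge5$, these results cover finitely many dimensions.

There is a candidate for the smallest value of $\delta$. A smooth point $x\in X$ is a *generalized Eckardt point* if the tangent hyperplane section at $x$ is a cone with vertex $x$.

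**(0.2) Theorem** (Abban–Zhuang [AZ1]). *Let $x$ be a generalized Eckardt point of a smooth Fano hypersurface $X$. Assume that the base of the cone is K-semistable if it is Fano. Then the local stability threshold of $X$ at $x$ is*
$$\delta_{n,d}=\frac{n(n+1)}{(n+d-1)(n+2-d)}.$$

Abban and Zhuang suggest that this local value is the global one, and that the hypersurfaces with such a point are the least stable smooth ones. We prove both statements for $n\ge10d^4$ (Theorem 2.1).

The excess $\delta_{n,d}-1$ is only of order $d^2/n^2$, but for $d\ge4$ it pays for one hyperplane section. This allows us to treat isolated singularities. In the same range of dimensions, we decide K-stability for all hypersurfaces with ordinary multiple points, and in particular for all nodal ones (Theorem 2.3). We do not settle these questions in lower dimensions.

In §2 we state the theorems and reduce them to three propositions. The tools are developed in §3–7, and the propositions are proved in §8 and §9.

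## 1 – Notation and conventions

We work over $\mathbf C$. Throughout, $X=\{F=0\}\subset\mathbf P^N$ has degree $d\ge3$ and dimension $n=N-1$. We put $a=d-1$, $r=n+1-a$, $T=\mathbf C[x_0,\dots,x_N]$ and $R=T/(F)$.

**(1.1)** A *klt ring* is a finitely generated graded normal Gorenstein domain $B$ with klt spectrum, $B_0=\mathbf C$ and $B_1\neq0$. We write $\Omega_B$ for a generator of its canonical module.

A *valuation* on $B$ means $\omega=t\deg+c\operatorname{ord}_E$, where $t$ and $c\ge0$ are rational and $E$ is a prime divisor over $\operatorname{Proj}B$. Its log discrepancy is the logarithmic order of $\Omega_B$:
$$A(\omega)=\max\Big\{\sum\omega(f_i)-\omega\Big(\frac{df_1\wedge\dots\wedge df_{\dim B}}{\Omega_B}\Big)\ :\ f_i\in\operatorname{Frac}(B)^*\Big\}.\tag{1.1.1}$$
We put
$$\bar S(\omega)=\dim B\cdot\lim_k\ \max\frac{\sum\omega(f_i)}{k\dim B_k},$$
where the maximum is over the bases $(f_i)$ of $B_k$. The same formula defines $\bar S$ for linearly bounded multiplicative filtrations. For $B=R$ and $\omega=\operatorname{ord}_E$, this is $n+1$ times the expected vanishing order of $\mathcal O_X(1)$. Hence
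$$\delta(X)=\frac{n+1}{r}\,\mu(X),\qquad\text{where}\quad \mu(X)=\inf_E\frac{A(\operatorname{ord}_E)}{\bar S(\operatorname{ord}_E)}.$$
The value $\delta=\delta_{n,d}$ corresponds to $\mu=n/(n+a)$.

**(1.2)** We freely use inversion of adjunction [KM, Ka], and the fact that two filtrations of a vector space have a common compatible basis. We also use the following facts; see [BJ] for the first two.

(a) Let $\eta>0$, let $k$ be large and divisible, and let $g$ be the product of a basis of $B_k$. Then $\dim B\cdot\omega(g)/\deg g\le(1+\eta)\bar S(\omega)$ for all $\omega\ge0$.

(b) The value of $\bar S$ on the filtration generated by $\omega|_{B_k}$ tends to $\bar S(\omega)$, for $k$ large and divisible.

(c) If $G\in B_e$ is prime, the filtration induced by $\omega$ on $B/(G)$ has $\bar S=\bar S(\omega)-\omega(G)/e$. This follows from the exact sequences $0\to B_{k-e}\to B_k\to(B/G)_k\to0$.

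## 2 – Main results

**Smooth hypersurfaces.** Our first result gives the optimal bound.

**(2.1) Theorem.** *Let $X$ be smooth, with $d\ge3$ and $n\ge10d^4$. Then $\delta(X)\ge\delta_{n,d}$, with equality if and only if $X$ has a generalized Eckardt point.*

*Proof.* Suppose that $\mu(X)\le n/(n+a)$. As $n>a(a-1)$, we have $\delta(X)<(n+1)/n$, so Theorem 0.1 applies. Proposition 8.1 gives $\mu(X)=n/(n+a)$. This proves the inequality, in fact for all $n\ge9d^4$. In case of equality, Proposition 8.2 provides a generalized Eckardt point.

Conversely, let $x=(1:0:\dots:0)$ be such a point, with tangent hyperplane $x_N=0$. The valuation $\operatorname{ord}_x$ on $R$ dominates the filtration induced by the weights $(0,1,\dots,1,d)$, for which $F$ has weight $d$. So $\bar S(\operatorname{ord}_x)\ge n+d-1$ by (1.2c), while $A(\operatorname{ord}_x)=n$. ∎

**(2.2) Corollary.** *In this range, the Fermat hypersurface has stability threshold exactly $\delta_{n,d}$.*

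**Singular hypersurfaces.** A singular point is *ordinary* if its projectivized tangent cone is smooth.

**(2.3) Theorem.** *Let $X$ have isolated singularities, with $d\ge4$ and $n\ge10d^4$. Then $X$ is klt, and the following hold.*

*(i) If $X$ is not K-stable, every divisor computing $\delta(X)$ is centred at a singular point, which is either non-ordinary or of multiplicity $d$.*

*(ii) If all singular points of $X$ are ordinary, then $X$ is K-stable if and only if it is not a cone.*

*Proof.* A general hyperplane section $Y$ is a smooth Fano hypersurface. The affine cone over $Y$ is klt, hence so is $\operatorname{Spec}R$, and so is $X$.

Assume that $\delta(X)\le1$, that is, $\mu(X)\le r/(n+1)$. Let $Z$ be the centre of a divisor computing $\delta(X)$. If $\dim Z>0$, then $Z$ meets $Y$. Lemma 3.1, together with the inequality of Theorem 2.1 in dimension $n-1\ge9d^4$, then gives
$$\mu(X)\ \ge\ \frac{n-1}{n-1+a}\ >\ \frac{r}{n+1}.$$
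The second inequality holds because $a>2$. This is a contradiction, so $Z$ is a point. It is singular by Proposition 8.1. By Proposition 9.1, it is not an ordinary point of multiplicity less than $d$. This proves (i).

A hypersurface with a point of multiplicity $d$ is a cone. The blow-up of its vertex has $A=r-1$ and $\bar S=n$, so a cone has $\delta<1$. Thus (ii) follows from (i). ∎

**(2.4) Remark.** The word "ordinary" cannot be omitted in (ii). The hypersurface $x_0^2x_1^{d-2}+x_2^d+\dots+x_N^d=0$ has two singular points and is not a cone. It has a $\mathbf C^*$-action, so it is not K-stable.

## 3 – Adjunction and regular sequences

We record two known principles in the form we need. The first is the adjunction of Abban and Zhuang [AZ1].

**(3.1) Lemma.** *Let $B'$ and $B=B'/(G)$ be klt rings generated in degree one, with $\deg G=e$. Let $\mu>0$, and let $\Delta$ be a non-negative rational combination of divisors of forms not divisible by $G$. Assume that $A(\omega)\ge\mu\bar S(\omega)+\omega(\Delta)$ for all $\omega=\operatorname{ord}_E$ on $B$. Then*
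$$A(\omega)\ge\mu\bar S(\omega)+\omega(\Delta)+(1-\mu/e)\,\omega(G)$$
*for all $\omega=\operatorname{ord}_E$ on $B'$ whose centre meets $\operatorname{Proj}B$. If the assumption also holds for $\omega=\deg$, the conclusion holds for all $\omega\ge0$.*

*Proof.* Take a basis of $B_k$ compatible with the filtration induced by $\omega$, and lift it to $B'_k$ without changing the weights. Let $g$ be the product of the lifts, and put $c=\mu\dim B/((1+\eta)\deg g)$.

By (1.2a), the divisor $\Delta+c\operatorname{div}g$ is lc on $\operatorname{Proj}B$. So $\operatorname{div}G+\Delta+c\operatorname{div}g$ is lc near $\operatorname{Proj}B$. Evaluate $\omega$, let $k\to\infty$ and $\eta\to0$, and use (1.2c).

Under the additional assumption, the same argument applies at the vertices of the affine cones. It then applies everywhere, by homogeneity. ∎

The second is a case of Autissier's concavity lemma [Au].

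**(3.2) Lemma.** *Let $\omega\ge0$ be a valuation on a klt ring $B$. Let $f_1,\dots,f_q\in B_1$ be a regular sequence in the local ring $\mathcal O$ at its centre. Then $\bar S(\omega)\ge\sum\omega(f_i)$.*

*Proof.* For $u\in\mathbf R^q_{\ge0}$, filter $B_k$ by the ideals $J_u(t)=(f^\alpha:u\cdot\alpha\ge t)$ of $\mathcal O$. Ideals generated by monomials in a regular sequence intersect as monomial ideals do. Hence $J_u(t)\cap J_{u'}(t')\subset J_{u+u'}(t+t')$, and the total weight of $B_k$ is superadditive in $u$.

For a coordinate vector $u$, this weight is at least $\sum_{i\ge1}\dim B_{k-i}\sim k\dim B_k/\dim B$. Finally, $\omega$ dominates the filtration attached to $u=(\omega(f_i))$. ∎

## 4 – Extension of an optimal degeneration

In this Section we extend a minimizing valuation from $X$ to $\mathbf P^N$. Its minimality becomes an inequality on the resulting degeneration of $\mathbf P^N$.

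**(4.1)** For the rest of the paper, $X$ is klt, $n\ge9d^4$, and $\mu=\mu(X)\le n/(n+a)$. We fix a valuation $v=\operatorname{ord}_E$ computing $\mu$, with centre $Z$. Put
$$\varepsilon=1-\mu,\qquad\theta=r-(n+1)\mu=(n+1)\varepsilon-a .$$
Then
$$\varepsilon/\mu\ge a/n,\qquad\theta\ge-(a-1)\varepsilon,\tag{4.1.1}$$
with equality in either one exactly when $\mu=n/(n+a)$. Also, $\theta\ge0$ if and only if $\delta(X)\le1$.

The ring $\operatorname{gr}_vR$ is a klt ring. Indeed, on the degeneration of Theorem 0.1 the hyperplane class extends to a $\mathbf Q$-Cartier Weil divisor, whose multiples are Cohen–Macaulay sheaves [KM, 5.25]. Kawamata–Viehweg vanishing then identifies $\operatorname{gr}_vR$ with the section ring of a divisor $L_0$ on the central fibre such that $-K\sim rL_0$.

**(4.2)** For $s\ge0$ and $f\in T$, put
$$w_s(f)=\min_\alpha\big\{v(\partial^\alpha f|_X)+s|\alpha|\big\}.$$
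This is a Gauss valuation of the Taylor expansion of $f$, so it is multiplicative. Since $w_s(f)\le v(f|_X)$, there is a homomorphism $\operatorname{gr}_{w_s}T\to\operatorname{gr}_vR$. It is surjective for $s\gg0$, by finite generation, and it is not surjective for $s=0$.

As $v$ takes finitely many values on each $R_k$, there is a least $s$ for which it is surjective. This $s$ is rational and positive. We fix it, and set
$$w=w_s,\qquad P=\operatorname{gr}_wT,\qquad W=\operatorname{Spec}P .$$

The ring $P$ is bigraded by degree and weight, and $\dim P_k=\dim T_k$. We still write $F$ for the initial form of $F$. The part of $P$ of weight zero is the homogeneous coordinate ring of $Z$. We let $\mathfrak z\subset P$ be the ideal generated by the linear forms of weight zero, and $\omega(\mathfrak z)$ the minimum of $\omega$ on these forms.

Let $V\cong\mathbf C^{N+1}$ be the space of constant vector fields. For $D\in V$ we have $w(Df)\ge w(f)-s$. So $V$ acts on $P$ by commuting derivations of degree $-1$ and weight $-s$. They kill all elements of weight less than $s$.

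**(4.3) Lemma.** *(i) The ring $P$ is a klt ring, and $P/(F)=\operatorname{gr}_vR$. The initial form of $\Omega_T$ is $\Omega_P$, and*
$$A(w)=A(v)+w(F),\qquad\bar S(w)=\bar S(v)+w(F)/d .$$

*(ii) There is no derivation $\xi$ of $P$ such that $\xi F=1$ and $D=(DF)\,\xi$ for all $D\in V$.*

*Proof.* (i) The ring $P$ is a domain, so the surjection $P/(F)\to\operatorname{gr}_vR$ is bijective by a dimension count. Hence $P$ is a klt ring, by inversion of adjunction.

Rescale $w$ so that it takes integral values. Its Rees algebra is Gorenstein over $\mathbf C[t]$, and $t$ is prime in it. So $t^{-A(w)}\Omega_T$ generates the relative canonical module, and restricts to $\Omega_P$. Its residue along $t^{-w(F)}F$ is the corresponding generator for $v$. This gives the first formula. The second is (1.2c).

(ii) Such a $\xi$ has degree $-d$, so it is locally nilpotent, and $P=(\ker\xi)[F]$ as in [Wa]. Thus the generators of $\operatorname{gr}_vR$ lift to initial forms $\operatorname{in}f$ killed by $V$. This means that $w(\partial_if)>w(f)-s$ for all $i$. Hence $v(\partial^\alpha f)+s|\alpha|>v(f)$ for all $\alpha\ne0$. So $s$ could be decreased, a contradiction. ∎

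For $\theta\ge0$, the next inequality is a form of the twisted K-semistability of optimal degenerations [BLZ]. We need it for negative $\theta$ as well.

**(4.4) Proposition.** *Every bihomogeneous valuation $\omega$ on $P$ satisfies*
$$A(\omega)\ \ge\ \mu\bar S(\omega)+(1-\mu/d)\,\omega(F)+\theta\,\omega(\mathfrak z).$$

*Proof.* For a valuation $u$ on $T$, put
$$\Phi(u)=A(u)-\mu\bar S(u)-(1-\mu/d)\,u(F)-\theta\min_iu(x_i).$$
This does not change when a multiple of $\deg$ is added to $u$. By Lemma 3.1, it is non-negative if the centre of $u$ on $\mathbf P^N$ meets $X$. By Lemma 4.3, $\Phi(w)=0$.

Fix $\eta>0$. By (1.2b), there are bihomogeneous generators $g_i=\operatorname{in}f_i$ of $P$ such that the filtration defined by the weights $\omega(g_i)$ has $\bar S\ge\bar S(\omega)-\eta$. We include among them $F$ and a basis of $P_1$ compatible with $\omega$.

The map $f\mapsto(w(f),\omega(\operatorname{in}f))$ is an Abhyankar valuation with values in the lexicographic plane. So it is monomial on a suitable smooth model, on which we may assume that the $f_i$ and $\Omega_T$ are monomials up to units [KnK]. Replace its weights $(x,y)$ by $Mx+y$, with $M\gg0$. We obtain a valuation $u$ on $T$, centred in $X$, with
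$$u(f_i)=Mw(f_i)+\omega(g_i),\qquad A(u)=MA(w)+A(\omega).$$

Each $P_k$ has a basis of monomials in the $g_i$ that is compatible with our filtration. The same monomials in the $f_i$ form a basis of $T_k$. Hence $\bar S(u)\ge M\bar S(w)+\bar S(\omega)-\eta$. Substitute this in $\Phi(u)\ge0=M\Phi(w)$, and let $\eta\to0$. ∎

**(4.5) Corollary.** *Let $\omega\ge0$ be a valuation on $P$, not necessarily homogeneous for the weight. Then $A(\omega)\ge(1-a\varepsilon)\bar S(\omega)$. If $\omega(\mathfrak z)=0$, then $A(\omega)\ge\mu\bar S(\omega)$.*

*Proof.* For bihomogeneous $\omega$, this follows from Proposition 4.4, from (4.1.1), and from $\omega(\mathfrak z)\le\bar S(\omega)$.

In general, take a basis of $P_k$ compatible with $\omega$ whose components of highest weight also form a basis. Let $g$ and $g_0$ be the products of these two bases. By (1.2a) and the bihomogeneous case, $\operatorname{div}g_0$ is lc on $W$ with coefficient $(1-a\varepsilon)(N+1)/((1+\eta)\deg g)$. Off the zero set of $\mathfrak z$, the same holds with $\mu$ in place of $1-a\varepsilon$.

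Let $\mathbf C^*$ act through the weight, and let $t\to0$. Then $t\cdot\operatorname{div}g$ tends to $\operatorname{div}g_0$. For $x\in W$, the point $t\cdot x$ has a limit, at which the forms of weight zero take the same values as at $x$. By semicontinuity, both assertions about $g_0$ hold for $g$. Evaluate $\omega$ and pass to the limit. ∎

## 5 – Derivations of negative degree

We now construct valuations to which Proposition 4.4 will be applied. They are obtained by moving a given valuation along derivations of negative degree.

**(5.1)** A derivation $D\neq0$ of $P$ of negative degree is locally nilpotent. Let $\deg_Df$ be the largest $i$ with $D^if\ne0$, and put $\sigma(D)=-\bar S(-\deg_D)$. The sum of $\deg_D$ over a compatible basis of $P_k$ is $\sum_{i\ge1}\dim D^iP_k$. This has two consequences.

(a) If $D$ has degree $-b$, then $\sigma(D)\le1/b$. In particular, a derivation of degree $-1$ that is divisible by a linear form in its kernel has $\sigma\le\frac12$.

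(b) If $D$ has degree $-1$ and kills $P_1$, then $\sigma(D)<1$. Indeed, $\deg_Dg<\deg g$ for each of the finitely many generators $g$ of $P$. So there is $\kappa<1$ such that $D^iP_k=0$ for $i>\kappa k$.

**(5.2) Proposition.** *Let $\Gamma\subset W$ be an irreducible bihomogeneous subvariety of codimension $c\ge0$, whose ideal is generated at its generic point by $c$ linear forms. Let $D_1,\dots,D_m$ be commuting bihomogeneous derivations of degree $-1$. Assume that:*

*(i) they kill these $c$ forms and the linear forms of weight zero, and $D_iD_jF=0$;*

*(ii) $D_l=\pi_l\xi_l$, where $\pi_l\in P$ is bihomogeneous and killed by all the $D_i$, and the $\xi_l$ are regular and linearly independent at the generic point of $\Gamma$.*

*Then, for all integers $0\le J_l\le\operatorname{ord}_\Gamma(\xi_lF)$,*
$$\sum_lJ_l\big(1-\mu\sigma(D_l)\big)\ \le\ c\,\varepsilon-\theta\operatorname{ord}_\Gamma(\mathfrak z).$$

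Each factor $1-\mu\sigma(D_l)$ is at least $\varepsilon$, and it is strictly larger if $D_l$ kills $P_1$.

*Proof.* Extend $\operatorname{ord}_\Gamma$ to a Gauss valuation $\tilde\omega$ on $\operatorname{Frac}(P)(t_1,\dots,t_m)$, with $\tilde\omega(t_l)=-J_l$. Put
$$\omega(f)=\tilde\omega(e^{t\cdot\xi}f)=\min_\alpha\{\operatorname{ord}_\Gamma(\xi^\alpha f)-\alpha\cdot J\}.$$
Then $\omega(F)\ge0$ and $\omega(\mathfrak z)=\operatorname{ord}_\Gamma(\mathfrak z)$.

The $\xi_l$ are tangent to $\Gamma$, so they do not decrease $\operatorname{ord}_\Gamma$. Introduce the variables $t_l$ one at a time. At the $l$-th step, the value of $f$ decreases by at most $J_l\deg_{D_l}f$. Using a common compatible basis at each step, and Lemma 3.2, we get
$$\bar S(\omega)\ge c-\sum J_l\sigma(D_l).$$

Choose units $g_1,\dots,g_m$ at $\Gamma$ such that $\det(\xi_lg_i)$ is a unit. The unipotent flow $e^{t\cdot\xi}$ preserves $\Omega_P$. So the Jacobian of $e^{t\cdot\xi}f_0,\dots,e^{t\cdot\xi}f_N,g_1,\dots,g_m$ with respect to $\Omega_P\wedge dt$ is
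$$\pm\, e^{t\cdot\xi}\big(df_0\wedge\dots\wedge df_N/\Omega_P\big)\cdot\det(\xi_lg_i).$$
By (1.1.1), $A(\omega)\le A(\tilde\omega)=c-\sum J_l$. We conclude by Proposition 4.4. ∎

**(5.3) Corollary.** *If $D\in V$ acts non-trivially on $P$, then $DF\ne0$, and the vector field $D/DF$ has a pole along some divisor of $W$.*

*Proof.* Apply Proposition 5.2 with $\Gamma=W$. It shows that no non-zero bihomogeneous derivation of degree $-1$ kills both $F$ and the linear forms of weight zero. This gives $DF\neq0$.

If $\xi=D/DF$ were regular, it would also give $D'=(D'F)\xi$ for all $D'\in V$. This contradicts Lemma 4.3(ii). ∎

**(5.4)** Let $V'\subset V$ be the subspace killing $P_1$, and let $p$ be its codimension. Choose $D_1,\dots,D_p\in V$ and linear forms $y_1,\dots,y_p\in P$ of weight $s$ such that $D_iy_j=\delta_{ij}$. Then
$$P=P'[y_1,\dots,y_p],\qquad P'=\bigcap_{i\le p}\ker D_i,$$
and $P'$ is a klt ring. We call the linear combinations of $D_1,\dots,D_p$ *linear directions*.

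## 6 – Rank of the action and polar ideals

In this Section we assume that $DD'F=0$ for all $D,D'\in V$. For a subspace $U\subset V$, let $\operatorname{rk}U$ be the dimension of its general orbit in $W$. Let $(UF)$ be the ideal generated by the polars $DF$, for $D\in U$. Our goal is the following bound.

**(6.1) Proposition.** *One has $\operatorname{ht}(UF)\le\operatorname{rk}U$.*

**(6.2)** Let $\rho=\operatorname{rk}U\ge1$, and let $D_1,\dots,D_\rho\in U$ be general. After inverting a suitable invariant, $P$ becomes a polynomial ring over the invariants, in variables $\tau_1,\dots,\tau_\rho$ such that $D_l=\partial/\partial\tau_l$.

Order the monomials in $\tau$ by total degree, and then lexicographically. If $f$ has leading exponent $\alpha$, we call the invariant $D^\alpha f\in P$ its *leading coefficient*. Let $\Lambda_{k,\alpha}\subset P_{k-|\alpha|}$ be the space of leading coefficients of exponent $\alpha$ that come from $P_k$, and let $n_{k,\alpha}$ be its dimension.

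We write $\mathbf E_k$ for the average over $\alpha$ with weights $n_{k,\alpha}$, and put
$$\sigma_l=(N+1)\lim_k\mathbf E_k[\alpha_l]/k,\qquad\sigma=\sum_l\sigma_l .$$
The limits exist by [KK]. A common compatible basis shows that $\sigma_l\le\sigma(D_l)\le1$.

The valuation $-\deg_\tau$ has $A=-\rho$ and $\bar S=-\sigma$, and its value on $F$ is $-1$. So Proposition 4.4 gives
$$\mu\,(\sigma-1/d)\ \ge\ \rho-1.\tag{6.2.1}$$

Let $\Xi=\sum o_\Gamma\Gamma$ be the divisor of zeros of $D_1\wedge\dots\wedge D_\rho$ on $W$. We normalize degrees of homogeneous divisors so that the divisor of $f\in P_k$ has degree $k$.

**(6.3) Lemma.** *If $f\in P$ has leading exponent $\alpha$, then its leading coefficient vanishes along $(\min_l\alpha_l)\,\Xi$.*

*Proof.* Let $j=\min\alpha_l$; we may assume that $j>0$. After differentiating, we may also assume that $f=c\,(\tau_1\cdots\tau_\rho)^j+\text{lower terms}$.

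Let $\Gamma$ be a component of $\Xi$. The invariant inverted in (6.2) vanishes on $\Gamma$. So the foliation spanned by the $D_l$ is tangent to $\Gamma$, and $\operatorname{ord}_\Gamma$ restricts to a divisorial valuation on the field of invariants. Let $\mathcal O$ be the ring of this valuation and $\pi$ a uniformizer. Let $\eta$ generate the top-degree forms on $\mathcal O$ with a logarithmic pole along $\pi$.

Let $A_\Gamma$ be the logarithmic order of $d\tau\wedge\eta$ along $\Gamma$. Contracting this form with $D_1\wedge\dots\wedge D_\rho$ gives $\pm\eta$, which has logarithmic order zero. Hence $A_\Gamma\le-o_\Gamma$.

Choose positive integers $u_l$ for which $(j,\dots,j)$ is the unique exponent of $f$ of largest weight. Put $\tau'_l=\pi^{Mu_l}\tau_l$, with $M\gg0$. Then $\operatorname{ord}_\Gamma$ has a centre on $\operatorname{Spec}\mathcal O[\tau']$. Moreover $f'=\pi^{jM|u|}f/c$ lies in $\mathcal O[\tau']$, and it reduces to $(\tau'_1\cdots\tau'_\rho)^j$ modulo $\pi$.

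By inversion of adjunction, $\operatorname{div}\pi+\frac1j\operatorname{div}f'$ is lc. When we evaluate $\operatorname{ord}_\Gamma$, the powers of $\pi$ cancel, and we get
$$A_\Gamma\ \ge\ \tfrac1j(\operatorname{ord}_\Gamma f-\operatorname{ord}_\Gamma c)\ \ge\ -\tfrac1j\operatorname{ord}_\Gamma c .$$
Thus $\operatorname{ord}_\Gamma c\ge j\,o_\Gamma$. ∎

**(6.4) Lemma.** *One has $\sigma+\deg\Xi\cdot\min_l\sigma_l\le\rho\,(1+1/N)$.*

*Proof.* Let $\ell_{k,\alpha}$ be the degree of the moving part of $\Lambda_{k,\alpha}$. For each $\alpha$, take $f_\alpha\in P_k$ with general leading coefficient in $\Lambda_{k,\alpha}$. Lemma 6.3, applied to $\prod f_\alpha^{n_{k,\alpha}}$, gives
$$\mathbf E_k[\ell_{k,\alpha}]\le k-\mathbf E_k[|\alpha|]-\deg\Xi\cdot\min_l\mathbf E_k[\alpha_l].$$
So it is enough to prove that $\liminf\mathbf E_k[\ell_{k,\alpha}]/k\ge m/N$, where $m=N-\rho$. We may assume that $m\ge1$.

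The field $K$ of invariants of degree zero has transcendence degree $m$. As in [KK], fix a valuation of $K$ with value group $\mathbf Z^m$ and residue field $\mathbf C$. The dimension of a subspace of $K$ is then the number of its values. Fix a finite-dimensional $\Lambda_0\subset K$ whose set of values is $\{0,1\}^m$, and let $\ell_0$ be its degree on $\operatorname{Proj}P$.

Fix a pair $(j,\beta)$ with $n_{j,\beta}>0$. Dividing $\Lambda_{j,\beta}$ by one of its elements, view $\Lambda=\Lambda_0\Lambda_{j,\beta}$ as a subspace of $K$. Apply the Brunn–Minkowski inequality to the unions of the unit cubes placed at the values. For $n_{k,\alpha}>0$, it gives
$$\dim\Lambda^t\Lambda_{k,\alpha}\ \ge\ \big(n_{k,\alpha}^{1/m}+t\,n_{j,\beta}^{1/m}\big)^m\ \ge\ n_{k,\alpha}\big(1+m\,t\,n_{j,\beta}^{1/m}\,n_{k,\alpha}^{-1/m}\big).$$
Leading terms are $K$-linear, so the sum of these dimensions over $\alpha$ is at most $\dim\Lambda^tP_k$.

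On the other hand, resolve the base locus of $\Lambda$. Asymptotic Riemann–Roch and the Khovanskii–Teissier inequalities give, for $t=\lfloor xk\rfloor$ and $k\to\infty$,
$$\dim\Lambda^tP_k\le\big((1+x(\ell_{j,\beta}+\ell_0))^N+o(1)\big)\dim P_k .$$

Put $u_k=k\,\mathbf E_k[n_{k,\alpha}^{-1/m}]$ and $u=\limsup u_k$. The two bounds show that $u$ is finite. It is positive because $n_{k,\alpha}=O(k^m)$. Letting $x\to0$, we find
$$N(\ell_{j,\beta}+\ell_0)\ \ge\ m\,u\,n_{j,\beta}^{1/m}.$$
Now average over $\beta$. By Cauchy–Schwarz, $\mathbf E_j[n_{j,\beta}^{1/m}]\ge j/u_j$. The required inequality follows as $j\to\infty$. ∎

**(6.5)** *Proof of Proposition 6.1.* Suppose that $\operatorname{ht}(UF)\ge\rho+1$. Then $\rho\ne0$. If $\rho=1$, the field $D/DF$ does not depend on $D\in U$. It is therefore regular in codimension one, contrary to Corollary 5.3. So $\rho\ge2$.

We claim that $\deg\Xi\ge a$. The argument by polars is in the spirit of Pukhlikov's multiplicity bound [Pu]. Let $\mathcal G\subset T_W$ be the saturated subsheaf spanned by $U$. By Bertini's theorem,
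$$\Pi=\{D_1F=\dots=D_{\rho-1}F=0\}$$
is a complete intersection. The zeros of $(UF)$, and the singularities of $W$ and of $\mathcal G$, meet $\Pi$ in codimension at least two.

No component of $\Pi$ lies in $\Xi$. Indeed, off the zeros of $(UF)$, the tuples $(x,D_1,\dots,D_\rho)$ with $x\in\Pi$ form an irreducible variety, and the $D_l$ are independent at its general point.

Cut $\Pi$ by general forms down to the cone over a complete curve $C$, which avoids the three loci above. Along $C$, the map $dF:\mathcal G\to\mathcal O$ is surjective, and $D_1,\dots,D_{\rho-1}$ lie in its kernel. So, along $C$, the section $D_1\wedge\dots\wedge D_\rho$ of $\det\mathcal G$ is divisible by $D_\rho F$, which has degree $a$. As $C$ is a complete intersection, the claim follows.

Put $t=\sigma-(\rho-1)$. Since each $\sigma_l\le1$, we have $\min\sigma_l\ge t$. So Lemma 6.4 gives $d\cdot t\le1+\rho/N$. But (6.2.1) and (4.1.1) give $d\cdot t\ge1+da(\rho-1)/n$. These are incompatible for $\rho\ge2$. ∎

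## 7 – Linear forms on the extension

In this Section we assume that $\theta<1$, so that $\varepsilon<d/N$. We show that in small codimension, the linear forms of $P$ behave like coordinates.

**(7.1) Proposition.** *Let $\Lambda\subset P_1$ be a subspace generating an ideal $\mathfrak a$ of height $q$, with $1\le q\le2d+1$. Then $\dim\Lambda=q$, and $\mathfrak a$ is radical.*

*Proof.* Put $\varepsilon'=a\varepsilon$ and $\mu'=1-\varepsilon'$. Since $n\ge9d^4$, we have
$$q\varepsilon'<\tfrac17,\qquad2q^2\varepsilon'<\tfrac89<\mu'^2.\tag{7.1.1}$$
By Corollary 4.5 and Lemma 3.2, $\operatorname{lct}(\mathfrak a)\ge\mu'q>q-\frac17$.

Let $f_1,\dots,f_q\in\Lambda$ be general. By Bertini's theorem and adjunction, $Y=\{f_1=\dots=f_{q-1}=0\}$ is normal, and $(Y,\frac67C)$ is klt, where $C=Y\cap\{f_q=0\}$. So $C$ is reduced. On a surface, there is no log canonical threshold strictly between $\frac56$ and $1$ [Ko]. Hence $C$ has only nodes in codimension one. By Bertini's theorem, they lie in the zero set of $\mathfrak a$.

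It remains to exclude the existence of $f_0\in\Lambda$ outside the span of $f_1,\dots,f_q$. Given such a form, $C$ has a component $\Gamma$ on which $f_0\ne0$. It also has a component $\Gamma_1$ on which $\mathfrak a$ vanishes. The variety $W$ is smooth at the generic points of both. Let $h$ be the degree of $\Gamma$.

*An upper bound for $h$.* The ring $P$ is free over $\mathbf C[f_1,\dots,f_q]$. Choose a basis by lifting a basis of $P/(f_1,\dots,f_q)$ compatible with the powers of $f_0$. In this quotient, the multiples of $f_0^i$ of degree $k$ span a space of dimension at least $\dim\mathbf C[\Gamma]_{k-i}$. Hence $\bar S(\operatorname{ord}_{\Gamma_1})\ge q+h$. Corollary 4.5 gives $h\le q\varepsilon'/\mu'$.

*A lower bound for $h$.* An element of $P_k$ of order $m$ along $\Gamma$ has a leading form $\varphi\in\mathbf C(\Gamma)[f_1,\dots,f_q]_m$. On the normalization $\tilde\Gamma$, the coefficients of $\varphi$ can have poles only over the nodes.

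At a node, the completed local ring of $W$ is $\kappa[[x,y,f_1,\dots,f_q]]/(xy-G(f))$ with $G\ne0$, after an extension of the residue field. Here $x$ is a parameter on the branch of $\Gamma$ under consideration. Substituting $y=G/x$, we see that the coefficient of $x^{-i}$ in $\varphi$ is divisible by $(\operatorname{in}G)^i$.

After a general linear change of $f_1,\dots,f_q$, each of the finitely many forms $\operatorname{in}G$ involves $f_q$. So if $\varphi$ has degree $i$ in $f_q$, its poles have order at most $i$, and $f_0^i\varphi$ is regular on $\tilde\Gamma$. Filter the leading forms by $i$, and take the coefficient of $f_q^i$. We find that the graded piece of $P_k$ of order $m$ has dimension at most
$$\sum_{\alpha\in\mathbf N^{q-1}}\dim\mathbf C[\tilde\Gamma]_{k-|\alpha|}\ \sim\ \frac{hN}{k}\dim P_k ,$$
independently of $m$. Therefore $\bar S(\operatorname{ord}_\Gamma)\ge1/(2h)$. Corollary 4.5 gives $h\ge\mu'/(2q)$.

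The two bounds contradict (7.1.1). ∎

**(7.2) Corollary.** *One has $\operatorname{rk}V'\le d$.*

*Proof.* Let $\nu$ be the codimension of the image of the map $\operatorname{Proj}P\dashrightarrow\mathbf P^N$ defined by $P_1$. The orbits of $V'$ lie in the fibres of the corresponding map of affine cones, so $\operatorname{rk}V'\le\nu$. Suppose that $\nu>d$.

Let $\Gamma\subset W$ be the cone over a component of a general fibre. It has codimension $N-\nu$, and its ideal is generically generated by linear forms. Hyperplanes tangent to the image provide $d+1$ independent linear forms of order at least two along $\Gamma$.

These form a regular sequence by Proposition 7.1. Complete them by linear forms to a system of parameters at $\Gamma$. Lemma 3.2 gives $\bar S(\operatorname{ord}_\Gamma)\ge N-\nu+d+1$. As $\operatorname{ord}_\Gamma(\mathfrak z)=0$, Corollary 4.5 yields $\mu(d+1)\le N\varepsilon<d$. This is false, since $\varepsilon<1/(d+1)$. ∎

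## 8 – Centres in the smooth locus

We keep the assumptions of (4.1), and prove the two statements used for Theorem 2.1.

**(8.1) Proposition.** *If $X$ is smooth along $Z$, then $\mu=n/(n+a)$. Moreover, $Z$ is a point and $p=1$.*

*Proof.* We have $w(F)=s$. The elements $DF$ have weight zero, and they are the restrictions of the polars of $X$ to $Z$. So $DD'F=0$, and $(VF)$ has the same zeros as $\mathfrak z$. Put $q=\operatorname{ht}\mathfrak z$ and $\rho=\operatorname{rk}V$. Proposition 6.1 gives $q\le\rho$.

*Step 1: a bound on $\theta$.* Take a bihomogeneous valuation on $P'$ computing the log canonical threshold of $\mathfrak z\cap P'$, normalized to take the value $1$ on this ideal. It has $A\le q$, and $\bar S\ge q$ by Lemma 3.2.

Extend it to $P$ by giving each $y_i$ the value $-a$. We have $F=f+\sum y_iD_iF$, with $f\in P'$ and $D_iF\in\mathfrak z^a$. So the value of $F$ is non-negative, and Proposition 4.4 gives
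$$\theta\ \le\ (q-ap)\,\varepsilon.\tag{8.1.1}$$
From (6.2.1) and $\sigma\le\rho$ we get $\rho\varepsilon<1$. Hence $\theta<1$, and §7 applies.

*Step 2: $Z$ is a linear space.* The Gauss map of $X$ is finite on $Z$. It sends the zeros of $(V'F)$ on $Z$ into a $\mathbf P^{p-1}$, so $p$ general hyperplanes have no common point with them. It follows that $\operatorname{ht}(V'F)\ge q-p$. Proposition 6.1 and Corollary 7.2 now give $q-p\le d$.

On the other hand, (8.1.1) and (4.1.1) give $p\le1+(q-1)/a\le(q+1)/2$. Hence $q\le2d+1$. By Proposition 7.1, $Z$ is a linear space of dimension $k=q-1$, and $W\to\mathbf A^{k+1}$ is flat.

For every $z\in Z$, the $k$ linear forms defining $z$ cut out a reduced subscheme $W_z\subset W$. So Proposition 5.2 applies to its components, with $c=k$ and $\operatorname{ord}_\Gamma(\mathfrak z)=0$.

*Step 3: $\operatorname{rk}V'\le1$.* Let $z\in Z$ be general. The fields $D\in V$ with $DF(z)=0$ have rank $\rho-1\ge k$ along a component of $W_z$. If $\operatorname{rk}V'\ge2$, we may choose $\rho-1$ independent ones, of which one lies in $V'$. Proposition 5.2 with all $J_l=1$ then gives $(\rho-1)\varepsilon<k\varepsilon$, a contradiction.

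*Step 4: $\operatorname{rk}V'=0$.* Suppose that some $D\in V'$ acts non-trivially. By Corollary 5.3, $D/DF$ has a pole along a prime divisor $\Gamma_1$.

Assume first that $k\ge1$. Then $\Gamma_1$ dominates the zero set in $Z$ of an irreducible factor $\pi$ of $DF$. Take a general point $z$ of this set, and a component $\Gamma$ of $W_z$ through a general point of $\Gamma_1$. At $\Gamma$, the form $\pi$ is a local equation of $\Gamma_1$. So we can write $D=\pi^o\xi$, where $\xi$ is regular and non-zero along $\Gamma$, and $\xi F$ vanishes on $\Gamma$.

Since $p\ge\rho-1\ge k$, there are $k-1$ independent linear directions whose polars vanish at $z$. They are independent of $\xi$, because $\xi$ kills the $y_i$. Proposition 5.2, applied to these $k$ fields, gives $k\varepsilon<k\varepsilon$.

Assume now that $k=0$. We may suppose that $\mathfrak z=(x_0)$ and $DF=x_0^a$. Write $D=x_0^o\xi$, with $\xi$ regular and $o$ maximal; then $o<a$. As $\operatorname{div}x_0$ is reduced, $\xi$ is non-zero along one of its components. Proposition 5.2 and (4.1.1) give
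$$(a-o)\big(1-\mu\sigma(D)\big)\ \le\ \varepsilon-\theta\ \le\ a\varepsilon .$$
If $o=0$, this contradicts $\sigma(D)<1$. If $o\ge1$, it contradicts $\sigma(D)\le\frac12$.

*Step 5: conclusion.* We now have $p=\rho\ge q$. So (4.1.1) and (8.1.1) give
$$-(a-1)\varepsilon\ \le\ \theta\ \le\ -(a-1)\,p\,\varepsilon .$$
As $a\ge2$, it follows that $p=q=1$, and that equality holds in (4.1.1). ∎

**(8.2) Proposition.** *If $X$ is smooth and $n\ge10d^4$, then $Z$ is a generalized Eckardt point.*

*Proof.* By Proposition 8.1, there are a linear form $y$ of weight $s$ and a field $D\in V$ with $Dy=1$. Let $T'\subset T$ be the kernel of $D$, and put $v'=w|_{T'}$. Then $\operatorname{gr}_{v'}T'=P'$, and $w$ is the Gauss extension of $v'$ with $w(y)=s$.

Hence $\varphi=F|_{y=0}$ satisfies $v'(\varphi)\ge s$. Lemma 4.3 gives $A(v')=A(v)$, a number which we call $A$. It also gives $\bar S(v)=\bar S(v')+sa/d$. Since $\bar S(v)=(1+a/n)A$, we obtain
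$$\beta:=A-\bar S(v')=\frac ad\Big(s-\frac{d\cdot A}{n}\Big).\tag{8.2.1}$$
The K-semistability of $\mathbf P^n$ gives $\beta\ge0$.

A hyperplane section of a smooth hypersurface has isolated singularities. So $X''=\{\varphi=x_0=0\}$ is smooth for a general linear form $x_0\in T'$. It has dimension $n-2\ge9d^4$, so it is K-semistable by Proposition 8.1. Put $\mu''=1-a/(n-1)$. Apply the last assertion of Lemma 3.1 twice, first with $G=\varphi$ and then with $G=x_0$. This gives
$$A\ \ge\ \mu''\bar S(v')+(1-\mu''/d)\,s .$$
By (8.2.1), this reduces to $(1-\mu'')\beta\le0$. So $\beta=0$.

Since $\mathbf P^n$ is K-polystable, $v'$ comes from a one-parameter subgroup [BX, Thm. 4.1]. Thus it is monomial in some coordinates $x_0,\dots,x_n$, with weights $0,u_1,\dots,u_n$. By (8.2.1), $s=\frac dn\sum u_i$.

The equation of $X''$ has weight at least $s$. Smooth hypersurfaces of degree at least three are GIT stable, so all the $u_i$ are equal. Now $v'(\varphi)\ge s$ means that $\varphi$ does not involve $x_0$. ∎

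## 9 – Ordinary multiple points

We conclude with the statement used for Theorem 2.3.

**(9.1) Proposition.** *In the situation of (4.1), assume that $d\ge4$ and $\delta(X)\le1$. Then $Z$ is not an ordinary singular point of multiplicity $e<d$.*

*Proof.* Suppose that $Z=(1:0:\dots:0)$ is such a point. Write
$$F=x_0^{d-e}G(x_1,\dots,x_N)+\text{terms of higher order at }Z,$$
where $G$ defines a smooth hypersurface. Put $u=\min_{i\ge1}v(x_i)>0$. Linear forms lift uniquely from $R$ to $T$, so $s\ge u$. The partial derivatives of $G$ have no common zero, so $\min_iv(\partial_iF)=(e-1)u$. Hence $w(F)=s+(e-1)u$.

If $s=u$, then $w=s\operatorname{ord}_Z$. Lemma 4.3 gives
$$\mu=\frac{n+1-e}{n+1-e/d}>\frac r{n+1},$$
contrary to $\delta(X)\le1$. So $s>u$.

Let $z_1,\dots,z_N\in P_1$ be the classes of $x_1,\dots,x_N$ in weight $u$. They are killed by $V$, and
$$DF=x_0^{d-e}\,(DG)(z)\qquad\text{for all }D\in V .$$
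In particular, $DD'F=0$.

We have $\theta\ge0$ and $\mathfrak z=(x_0)$. Proposition 4.4, applied to a component of $\operatorname{div}x_0$, gives $\theta\le\varepsilon$. Hence $\varepsilon\le a/n<\frac12$. The same proposition now shows that every bihomogeneous linear form has a reduced divisor.

Apply Proposition 5.2 along the components of $\operatorname{div}x_0$, with all $J_l=1$. Its right-hand side is at most $\varepsilon$. So $p\le1$, and every $D\in V'$ vanishes along $\operatorname{div}x_0$. Hence $\sigma(D)\le\frac12$ for all $D\in V'$ acting non-trivially, and (6.2.1) gives $\operatorname{rk}V'\le1$.

Since $p\le1$, the forms $DG$ with $D\in V'$ span a subspace of codimension at most one in a base point free system. So their common zeros in $\mathbf C^N$ lie on finitely many lines through the origin.

Suppose that $\operatorname{rk}V'=1$. The field $D/DF$ is the same for all $D\in V'$ acting non-trivially. By Corollary 5.3, it has a pole along a prime divisor $\Gamma$, on which $(V'F)$ must vanish. By the previous paragraph, $\Gamma$ is a component of $\operatorname{div}\ell$, where $\ell$ is either $x_0$ or a non-zero linear combination of the $z_i$.

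Write $D=\ell^o\xi$, with $\xi$ regular and non-zero along $\Gamma$. Then $\xi F$ vanishes on $\Gamma$. Proposition 5.2 gives $1-\mu\sigma(D)\le\varepsilon$, contrary to $\sigma(D)<1$.

So $V'$ acts trivially. Then $p=1$, and the image of $z:W\to\mathbf C^N$ lies on a line. Therefore a linear direction $D$ satisfies $DF=x_0^{d-e}\ell^{\,e-1}$, for a linear form $\ell$ of weight $u$. As $d\ge4$, one of the two exponents is at least $2$. Proposition 5.2, applied along a component of the corresponding divisor with $J=2$, gives $2\varepsilon\le\varepsilon$. This contradiction ends the proof. ∎
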